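\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fp}{\mathrm{f.p.}\!\int}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Large periodic waves in the generalized KdV equation]{\bf On stability of large periodic waves in the generalized Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic traveling waves of arbitrary amplitude in the equation $u_t+(u_{xx}+f(u))_x=0$. We prove that all of them are spectrally stable with respect to localized perturbations if and only if $f'''\le 0$. For $f(u)=u^p$ with $p>1$, the positive waves with zero integration constant are all spectrally stable if and only if $p\le 3$, and every positive wave is orbitally stable with respect to co-periodic perturbations if $p\le 5$. The proofs rest on a comparison principle for integrals over the range of the wave and use neither integrability nor numerical computations.
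\end{abstract}

\maketitle

\section{Introduction}

Unidirectional long waves in a dispersive medium are modeled by the generalized Korteweg--de Vries (gKdV) equation
\begin{equation}
\label{gkdv}
u_t+\bigl(u_{xx}+f(u)\bigr)_x=0 .
\end{equation}
For $f(u)=u^p$, its solitary waves are stable if $1<p<5$ and unstable if $p>5$ \cite{BSS,PW}. Much less is known about periodic waves, whose perturbations may either keep the period of the wave or be localized on the line.

The integrable cases, in which $f$ is quadratic or cubic, are well understood. KdV cnoidal waves are orbitally stable under co-periodic perturbations \cite{McK,ABS} and spectrally stable on the line \cite{BD}. The modified KdV equation has both stable and unstable waves \cite{BJK,DN}.

For general $f$, co-periodic stability has been reduced to the signs of certain Jacobians of the period, mass, and momentum \cite{J,BJK,BMR16}. Similar Jacobians govern the spectrum on the line near the origin \cite{BJ,BMR21}. These signs have been found for small waves and for nearly solitary waves \cite{J,BMR20}, for special families given by elliptic functions (see \cite{BHJ} for the modulational index when $p=3/2$), and otherwise numerically \cite{BMR16}. The entire spectrum on the line has been determined for small waves by Haragus and Kapitula \cite{HK} and explored numerically for large ones \cite{BHM}. Two questions have, to our knowledge, remained open.
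\begin{itemize}
\item Are there non-integrable equations (\ref{gkdv}) whose periodic waves are spectrally stable on the line at every amplitude, and which are they?
\item Is every positive periodic wave stable under co-periodic perturbations when the power $p$ is at most critical?
\end{itemize}

We answer both questions. Our starting point is the work of Locke and Pelinovsky \cite{LP} on a local model for shallow water waves. They express the constrained Morse index of a smooth wave through derivatives of the period and mass integrals, rescale these integrals to a fixed interval, and find the sign of the resulting determinant from inequalities between the integrands. We follow this plan for (\ref{gkdv}). The new observation is that, on the fixed interval, the whole stability problem depends monotonically on one function.

\subsection{Periodic waves and their linearization}

Let $f$ be smooth on an open interval $I$ and let $F'=f$. A {\em periodic wave} is a solution $u=\phi(x-ct)$ with a nonconstant periodic profile $\phi:\R\to I$. The profile satisfies
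\begin{equation}
\label{ode}
\phi''+f(\phi)-c\phi=a
\end{equation}
for a constant $a$. We denote its minimal period by $T$, its extreme values by $u_-<u_+$, and we put $\Delta:=u_+-u_-$. After a translation, $\phi$ is even and decreases from $u_+$ to $u_-$ on $[0,T/2]$. Integration of (\ref{ode}) gives $(\phi')^2=Q(\phi)$, where
\begin{equation}
\label{Q}
Q(u)=E+2au+cu^2-2F(u)=(u-u_-)(u_+-u)R(u)
\end{equation}
and $E$ is another constant. The function $R$ is smooth and positive on $[u_-,u_+]$. In terms of divided differences (Appendix \ref{app}),
\begin{equation}
\label{R}
R(u)=2F[u_-,u,u_+]-c, \qquad R^{(j)}(u)=\frac{2\,\overline{f^{(j+1)}}}{(j+1)(j+2)},\quad j\ge1,
\end{equation}
where the bar denotes a weighted average over the smallest interval containing $u_-,u,u_+$.

In the moving frame, the linearization of (\ref{gkdv}) is
\begin{equation*}
v_t=\partial_x\mathcal{L}v,\qquad \mathcal{L}:=-\partial_x^2+c-f'(\phi),\qquad \mathcal{L}\phi'=0 .
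\end{equation*}
The wave is {\em spectrally stable} if the spectrum of $\partial_x\mathcal{L}$ in $L^2(\R)$ lies on $i\R$. By Floquet theory, $\lambda$ belongs to this spectrum exactly when
\begin{equation}
\label{floquet}
\partial_x\mathcal{L}v=\lambda v,\qquad v(x+T)=e^{2\pi i\xi}v(x)
\end{equation}
has a nonzero solution for some $\xi\in[0,1)$. Spectral stability therefore also covers perturbations whose period is any multiple of $T$.

For $T$-periodic solutions of (\ref{gkdv}), the mass, momentum, and energy are
\begin{equation}
\label{conserved}
M=\int_0^T u\,dx,\qquad P=\frac12\int_0^T u^2dx,\qquad H=\int_0^T\Bigl(\frac12u_x^2-F(u)\Bigr)dx .
\end{equation}

\subsection{Main results}

Let $\ell$ be the affine function with $\ell(u_\pm)=\sqrt{R(u_\pm)}$. The first theorem concerns localized perturbations.

\begin{theorem}
\label{theorem-1}
{\rm (i)} A periodic wave is spectrally stable if
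\begin{equation}
\label{chord}
\sqrt{R(u)}\ge \ell(u),\qquad u\in[u_-,u_+].
\end{equation}
{\rm (ii)} All periodic waves with values in $I$ are spectrally stable if and only if $f'''\le0$ on $I$.

\noindent
{\rm (iii)} Let $f(u)=u^p$ on $I=(0,\infty)$. If $1<p\le3$, every periodic wave with $a\le0$ is spectrally stable. If $p>3$, the waves with $a=0$, $c=1$, and sufficiently small amplitude are spectrally unstable.
\end{theorem}

\begin{remark}
Part {\rm (ii)} gives stability of all positive waves for $f(u)=u^p$ with $1<p\le2$, which includes the Schamel equation, and for $f(u)=u\log u$. It also gives stability of all waves, including those that change sign, for the defocusing nonlinearities $f(u)=-u^{2m+1}$.
\end{remark}

\begin{remark}
The threshold $p=3$ was found for small waves in \cite{HK}. Part {\rm (iii)} removes the restriction on the amplitude from the stability half of that result. The instability in {\rm (ii)} and {\rm (iii)} is the known Benjamin--Feir instability \cite{HK,BMR21}. We include a short proof of it for completeness.
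\end{remark}

The second theorem concerns co-periodic perturbations.

\begin{theorem}
\label{theorem-2}
Let $\phi$ be a periodic wave for which one of the following holds on $(u_-,u_+]$:
\begin{itemize}
\item[(a)] $f'''\le0$;
\item[(b)] $f''\ge0$ and $f''(u)/(u-u_-)^3$ is nonincreasing.
\end{itemize}
Then there exist $\delta,C>0$ such that every solution $u\in C([0,t_*),H^1_{\rm per})$ of (\ref{gkdv}) which conserves (\ref{conserved}) and has $\|u(0)-\phi\|_{H^1_{\rm per}}\le\delta$ satisfies
\begin{equation}
\label{orbital}
\inf_{z\in\R}\|u(t)-\phi(\cdot+z)\|_{H^1_{\rm per}}\le C\|u(0)-\phi\|_{H^1_{\rm per}},\qquad t\in[0,t_*).
\end{equation}
Condition {\rm (b)} holds for every positive wave if $f(u)=u^p$ with $1<p\le5$.
\end{theorem}

\begin{remark}
The range of powers is sharp: for $p>5$, positive waves of large period have an unstable co-periodic eigenvalue \cite{BJ}. Positivity cannot be dropped either, since some sign-changing waves for $p=3$ are unstable under co-periodic perturbations \cite{BJK,DN}. As in \cite{BMR16}, the bound (\ref{orbital}) is asserted for as long as the solution exists. Smooth solutions satisfy the conservation hypothesis.
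\end{remark}

\begin{remark}
The critical power is included. A stability threshold within an explicit positive family for $p=5$ was reported in \cite{AN}. Theorem \ref{theorem-2} shows that this family has no unstable members. The sign of the derivative of $P$ in $c$ does not decide the matter, because $M$ supplies a second constraint.
\end{remark}

\subsection{Discussion}

Both theorems use the quantity $\zeta=\phi'v_x-\phi''v$, which is the variation of the first integral (\ref{Q}). As a function of $u=\phi(x)$, it turns (\ref{floquet}) into
\begin{equation*}
\zeta_{uuu}=\mp\lambda\,Q(u)^{-3/2}\zeta ,
\end{equation*}
with the upper sign where $\phi'>0$. This is a cubic string, an equation familiar from the theory of Degasperis--Procesi peakons \cite{LS}. The wave enters only through the weight $Q^{-3/2}$, so two waves with the same values of $Q'(u_\pm)$ can be compared pointwise.

For Theorem \ref{theorem-1}, the reference wave is a M\"obius image of $\cos\theta$, whose linearization is an Airy equation. We use the known fact that Airy modes of opposite Krein signature do not collide away from the origin \cite{HK,KDT}. The device of combining three conserved quadratic forms into a definite one comes from the integrable theory \cite{ND}. Here integrability is needed only for the reference wave. For Theorem \ref{theorem-2}, the reference waves interpolate between the harmonic oscillation and the critical solitary wave.

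We do not prove nonlinear stability under localized perturbations, and we do not claim that (\ref{chord}) is necessary for the stability of an individual large wave.

Theorem \ref{theorem-1} is proven in Section \ref{sec-2} and Theorem \ref{theorem-2} in Section \ref{sec-3}. Appendix \ref{app} collects the facts about divided differences and finite-part integrals that we use.

\section{Spectral stability of periodic traveling waves}
\label{sec-2}

In this section we compare the Floquet problem (\ref{floquet}) with the one for a harmonic oscillation. We first identify the waves that satisfy (\ref{chord}).

\begin{lemma}
\label{lem-chord}
The function $\sqrt R$ is concave on $[u_-,u_+]$, so that (\ref{chord}) holds, in each of the following cases:
\begin{itemize}
\item $f'''\le0$ on $[u_-,u_+]$;
\item $f(u)=u^p$ with $2<p\le3$, $u_->0$, and $a\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
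In the first case $R$ is concave by (\ref{R}), and hence so is $\sqrt R$.

In the second case, formula (\ref{R}) with $F(u)=u^{p+1}/(p+1)$ extends $R$ to a $C^2$ function on $[0,u_+]$, with $R'>0$ and $R'''\le0$ for $u>0$. Put $\Gamma:=(R')^2-2RR''$. Then
$$
(\sqrt R)''=-\tfrac14\Gamma R^{-3/2},\qquad \Gamma'=-2RR''' .
$$
Since $R$ increases, it suffices to find a point of $[0,u_-)$ at which $R\ge0$ and $\Gamma\ge0$. A zero of $R$ is such a point. If $R$ has no zero in $[0,u_-)$, then $R(0)>0$, and we show that $\Gamma(0)\ge0$. From (\ref{Q}),
$$
(u_-+u_+)R(0)-u_-u_+R'(0)=Q'(0)=2a\le0 .
$$
With $n:=p-2\in(0,1]$, we have
$$
R'(0)=\frac{2}{p+1}\,\frac{u_+^{n+1}-u_-^{n+1}}{\Delta},\qquad R''(0)=\frac{4}{p+1}\,\frac{u_+^{n}-u_-^{n}}{\Delta}.
$$
The inequality $u_+^nu_-\le u_-^nu_+$ gives $(u_-+u_+)R''(0)\le2R'(0)$. Therefore
$$
2R(0)R''(0)\le\frac{4u_-u_+}{(u_-+u_+)^2}R'(0)^2\le R'(0)^2. \qedhere
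$$
\end{proof}

We now move the problem to a fixed interval. Set $\ell_\pm:=\ell(u_\pm)$ and $\omega:=\sqrt{\ell_+\ell_-}$. The M\"obius map
\begin{equation*}
y:=\frac{\ell_+(u-u_-)-\ell_-(u_+-u)}{\Delta\,\ell(u)}
\end{equation*}
takes $[u_-,u_+]$ onto $[-1,1]$ and satisfies
\begin{equation}
\label{mobius}
y_u=\frac{2\omega^2}{\Delta\,\ell^2},\qquad 1-y^2=\frac{4\omega^2(u-u_-)(u_+-u)}{\Delta^2\ell^2}.
\end{equation}
Along $u=\phi(x)$ we get $y_x^2=\omega^2\beta^2(1-y^2)$, where $\beta:=\sqrt R/\ell$. Hence $y=\cos\theta$ for a smooth angle $\theta(x)$ with
$$
\theta_x=\omega\beta,\qquad \theta(0)=0,\qquad \theta(x+T)=\theta(x)+2\pi .
$$
Since $\beta$ is a smooth function of $y$ and equals $1$ at $y=\pm1$, we can write
\begin{equation}
\label{kappa}
\beta^{-3}=1-\kappa(\theta)\sin^2\theta
\end{equation}
with a smooth $2\pi$-periodic function $\kappa$. Condition (\ref{chord}) says that $\kappa\ge0$.

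Dots denote derivatives in $\theta$. For $\xi\in(0,1)$, let $X_\xi$ be the space of smooth functions with $h(\theta+2\pi)=e^{2\pi i\xi}h(\theta)$. Such functions expand as $h=\sum h_ke^{ik\theta}$ over $k\in\xi+\Z$. In this section $\langle h,\chi\rangle$ is the mean value of $h\bar\chi$ over a period. Define
$$
\mathcal{W}h:=\dot y\dot h-\ddot yh,\qquad
\mathcal{E}(h,\chi):=\langle\dot h,\dot\chi\rangle-\langle h,\chi\rangle=\sum_k(k^2-1)h_k\bar\chi_k .
$$
Since $\dddot y=-\dot y$, we have
\begin{equation}
\label{Wdot}
\partial_\theta(\mathcal{W}h)=\dot y\,(\ddot h+h).
\end{equation}
No $k\in\xi+\Z$ equals $0$ or $\pm1$. Thus $\partial_\theta$ and $\partial_\theta^2+1$ are invertible on $X_\xi$, the operator $\mathcal{W}$ is injective, and the form $\mathcal{E}$ is nondegenerate. The following lemma rewrites (\ref{floquet}) in these terms.

\begin{lemma}
\label{lem-transform}
Let $\lambda\ne0$, $\xi\in(0,1)$, and $\Lambda:=\lambda/\omega^3$. Problem (\ref{floquet}) has a nonzero solution if and only if there is a nonzero $h\in X_\xi$ such that $g:=\dddot h+\dot h$ satisfies
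\begin{equation}
\label{strong}
\mathcal{W}g=-\Lambda\beta^{-3}\,\mathcal{W}h .
\end{equation}
Equation (\ref{strong}) is equivalent to
\begin{equation}
\label{weak}
\mathcal{E}(g+\Lambda h,\chi)=\Lambda\langle\kappa\,\mathcal{W}h,\mathcal{W}\chi\rangle\qquad\mbox{for all }\chi\in X_\xi .
\end{equation}
\end{lemma}

\begin{proof}
Away from the zeros of $\phi'$, we write $\partial_u=(\phi')^{-1}\partial_x$ and $\partial_y=\dot y^{-1}\partial_\theta$. Identities between smooth functions extend to these zeros by continuity.

Let $v\ne0$ solve (\ref{floquet}) and put $\zeta:=\phi'v_x-\phi''v$. From $\mathcal{L}\phi'=0$ we get $\zeta_x=-\phi'\mathcal{L}v$, and therefore
\begin{equation}
\label{string}
\zeta_u=-\mathcal{L}v,\qquad \zeta_{uu}=-\frac{\lambda v}{\phi'},\qquad \zeta_{uuu}=-\frac{\lambda\zeta}{(\phi')^3}.
\end{equation}
In particular, $\zeta\not\equiv0$. Put $Z:=y_u\zeta$. Using (\ref{mobius}) and $\ell_{uu}=0$, we compute
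$$
Z_y=\zeta_u-\frac{2\ell_u}{\ell}\zeta,\qquad
Z_{yy}=\frac{\Delta}{2\omega^2}\bigl(\ell^2\zeta_{uu}-2\ell\ell_u\zeta_u+2\ell_u^2\zeta\bigr),\qquad
Z_{yyy}=\frac{\zeta_{uuu}}{y_u^2}.
$$
(This is the classical M\"obius covariance of the third derivative.) Since $y_u\phi'=\omega\beta\dot y$, the last equation of (\ref{string}) is equivalent to
\begin{equation}
\label{Zeq}
\dot y^3Z_{yyy}=-\Lambda\beta^{-3}Z .
\end{equation}
Both $Z$ and $Z_y$ belong to $X_\xi$. Define $h\in X_\xi$ by $\ddot h+h=Z_y$. By (\ref{Wdot}), $\mathcal{W}h-Z$ has zero derivative, so $Z=\mathcal{W}h$. Moreover, $g=\dot yZ_{yy}$, which gives
$$
\mathcal{W}g=\dot y^2\partial_\theta(g/\dot y)=\dot y^3Z_{yyy}.
$$
Thus (\ref{Zeq}) is (\ref{strong}).

Conversely, let $h\ne0$ solve (\ref{strong}). Then $Z:=\mathcal{W}h$ is nonzero, $Z_y=\ddot h+h$ is smooth, and (\ref{Zeq}) holds. So $\zeta:=Z/y_u$ satisfies the last equation of (\ref{string}), and $\zeta_u$ is a smooth function of $x$. The function $v:=-\lambda^{-1}\partial_x\zeta_u$ obeys
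$$
\phi'v_x-\phi''v=(\phi')^3\partial_u(v/\phi')=-\lambda^{-1}(\phi')^3\zeta_{uuu}=\zeta .
$$
Hence $v\neq0$ and $\zeta_u=-\mathcal{L}v$, so $v$ solves (\ref{floquet}).

For the last assertion, define $r\in X_\xi$ by $\dot r=\Lambda\kappa\,\mathcal{W}h$. By (\ref{kappa}),
$$
\mathcal{W}(\dot yr)=\dot y^2\dot r=\Lambda(1-\beta^{-3})\mathcal{W}h .
$$
Since $\mathcal{W}$ is injective, (\ref{strong}) is equivalent to $g+\Lambda h=\dot yr$. Integration by parts gives
$$
\mathcal{E}(\dot yr,\chi)=\langle\dot y\dot r+\ddot yr,\dot\chi\rangle-\langle\dot yr,\chi\rangle=\langle\dot y\dot r,\dot\chi\rangle-\langle\ddot y\dot r,\chi\rangle=\langle\dot r,\mathcal{W}\chi\rangle .
$$
Since $\mathcal{E}$ is nondegenerate, $g+\Lambda h=\dot yr$ is equivalent to (\ref{weak}).
\end{proof}

The sign of $\kappa$ now excludes unstable eigenvalues.

\begin{lemma}
\label{lem-stable}
If $\kappa\ge0$ and $\xi\in(0,1)$, then (\ref{floquet}) has no nonzero solution with ${\rm Re}\,\lambda\ne0$.
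\end{lemma}

\begin{proof}
Suppose it has one. Take $h\ne0$ from Lemma \ref{lem-transform} and put $Z=\mathcal{W}h$. We have $g_k=i\mu_kh_k$ with $\mu_k:=k-k^3$. Introduce the real numbers
$$
S_j:=\sum_k(k^2-1)\mu_k^j\,|h_k|^2,\qquad j=0,1,2 .
$$
Taking $\chi=h$ in (\ref{weak}) yields
$$
iS_1+\Lambda\bigl(S_0-\langle\kappa Z,Z\rangle\bigr)=0 .
$$
Since ${\rm Re}\,\Lambda\ne0$, it follows that $S_0=\langle\kappa Z,Z\rangle\ge0$ and $S_1=0$. Taking $\chi=g$ and using (\ref{strong}), we obtain
$$
S_2=S_2-i\Lambda S_1=-|\Lambda|^2\langle\kappa\beta^{-3}Z,Z\rangle\le0 .
$$
Consequently,
\begin{equation}
\label{sum}
\sum_k(k^2-1)(\mu_k+2\xi)(\mu_k-2+2\xi)|h_k|^2=S_2+(4\xi-2)S_1-4\xi(1-\xi)S_0\le0 .
\end{equation}
We claim that every coefficient on the left is strictly positive. The factor $k^2-1$ is negative only for $k=\xi$ and $k=\xi-1$. For these values,
$$
0<\mu_\xi=\xi(1+\xi)(1-\xi)<2-2\xi,\qquad -2\xi<\mu_{\xi-1}=-\xi(1-\xi)(2-\xi)<0 .
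$$
For $k\ge\xi+1$ we have $\mu_k=-k(k+1)(k-1)<-2\xi$. For $k\le\xi-2$ we have $\mu_k=|k|(|k|+1)(|k|-1)>2-2\xi$. This proves the claim, and (\ref{sum}) forces $h=0$, a contradiction.
\end{proof}

For small waves, the opposite sign of $\kappa$ produces an instability.

\begin{lemma}
\label{lem-unstable}
Consider a family of periodic waves with $u_\pm\to u_0\in I$ and $f'(u_0)-c\to\omega_0^2>0$. If
$$
\kappa_0:=\frac{3\omega_0^2f'''(u_0)-f''(u_0)^2}{24\,\omega_0^4}>0,
$$
then these waves are eventually spectrally unstable.
\end{lemma}

\begin{proof}
Let $b:=\Delta/2\to0$. By (\ref{R}), the functions $R$, $R'$, $R''$ tend uniformly to $\omega_0^2$, $f''(u_0)/3$, $f'''(u_0)/6$. Hence $(\sqrt R)''\to\frac23\omega_0\kappa_0$. From (\ref{interp}) and (\ref{mobius}),
$$
\beta-1=-\frac{b^2\ell}{\omega^2}\,\sqrt R\,[u_-,u,u_+]\,\sin^2\theta=-b^2\Bigl(\frac{\kappa_0}{3}+o(1)\Bigr)\sin^2\theta .
$$
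So $\kappa=-b^2(\kappa_0+o(1))$ uniformly in $\theta$. We choose
$$
\xi=b\sqrt{\kappa_0/3},\qquad \Lambda=2i\xi+b^2\nu,\qquad |\nu-\kappa_0|\le\kappa_0/2 .
$$
Let $w_k:=\mathcal{W}e^{ik\theta}=\frac{1-k}{2}e^{i(k+1)\theta}+\frac{1+k}{2}e^{i(k-1)\theta}$. With $Z=\mathcal{W}h$, equation (\ref{weak}) reads
$$
h_k=d_k\langle\kappa Z,w_k\rangle,\qquad d_k:=\frac{\Lambda}{(k^2-1)(\Lambda+i\mu_k)} .
$$
It is enough to find a nonzero square integrable solution of
$$
Z=\mathcal{K}Z:=\sum_kd_k\langle\kappa Z,w_k\rangle w_k .
$$
Indeed, $d_k=\mathcal{O}(|k|^{-5})$, so such a solution and the corresponding $h$ are smooth by bootstrapping.

Since $\mu_{\xi\pm1}=-2\xi\mp3\xi^2-\xi^3$, we have
$$
b^2d_{\xi\pm1}\to\frac{\pm i}{\nu\mp i\kappa_0},\qquad e^{-i\xi\theta}w_{\xi\pm1}\to1 .
$$
For all other $k$, we have $|d_k|\le C(1+|k|)^{-5}$ uniformly in $b$ and $\nu$, so these terms contribute $\mathcal{O}(b^2)$ to the norm of $\mathcal{K}$. Let $\Pi$ be the orthogonal projection onto constants in $L^2(\R/2\pi\Z)$. Then, in operator norm and uniformly in $\nu$,
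$$
e^{-i\xi\theta}\mathcal{K}e^{i\xi\theta}\to\frac{2\kappa_0^2}{\nu^2+\kappa_0^2}\,\Pi .
$$
For small $b$, the operator $\mathcal{K}$ therefore has a simple eigenvalue which is holomorphic in $\nu$ and converges uniformly to $2\kappa_0^2/(\nu^2+\kappa_0^2)$. By Hurwitz's theorem, this eigenvalue equals $1$ at some $\nu$ near $\kappa_0$. There ${\rm Re}\,\Lambda>0$, and Lemma \ref{lem-transform} gives an unstable eigenvalue.
\end{proof}

These four lemmas yield the first theorem.

\begin{proof}[Proof of Theorem \ref{theorem-1}]
(i) Lemma \ref{lem-stable} excludes eigenvalues off $i\R$ for $\xi\in(0,1)$. After conjugation by $e^{2\pi i\xi x/T}$, the operators in (\ref{floquet}) form a holomorphic family with fixed domain and compact resolvent. Their eigenvalues persist under small changes of $\xi$ \cite[Chapter VII]{Kato}. Hence there are no eigenvalues off $i\R$ for $\xi=0$ either.

(ii) If $f'''\le0$ on $I$, we apply (i) and Lemma \ref{lem-chord}. If $f'''(u_0)>0$, we choose $\omega_0$ so large that $\kappa_0>0$, and set $c=f'(u_0)-\omega_0^2$ and $a=f(u_0)-cu_0$. Then $u_0$ is a center of (\ref{ode}), and the small waves around it are unstable by Lemma \ref{lem-unstable}.

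(iii) Stability follows from (i) and Lemma \ref{lem-chord}, whose first case covers $1<p\le2$. For $a=0$ and $c=1$, the center is $u_0=1$ and $\omega_0^2=p-1$. This gives $\kappa_0=p(p-3)/12$, so Lemma \ref{lem-unstable} applies if $p>3$.
\end{proof}

\section{Orbital stability of periodic traveling waves}
\label{sec-3}

In this section we show that $\mathcal{L}$ is positive under the constraints coming from $M$ and $P$, modulo translations. Functions are real and $T$-periodic, and $\langle\cdot,\cdot\rangle$ is the inner product in $L^2(0,T)$. For smooth even functions we define
\begin{equation*}
\mathcal{B}(Y_1,Y_2):=\fp_0^{T/2}\frac{Y_1Y_2}{(\phi')^2}\,dx ,
\end{equation*}
where f.p.\ is the Hadamard finite part (Appendix \ref{app}). On quadratic polynomials in $\phi$, the form $\mathcal{B}$ is a negative multiple of the Hessian of the action used in \cite{BMR16}, whose entries are derivatives of the period, mass, and momentum. We will not need this interpretation.

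Put $s:=(\phi-u_-)/\Delta\in[0,1]$ and $\mathcal{N}:={\rm span}\{(1-s)^2,s^2\}$. The next lemma is a version of the constrained eigenvalue count in \cite{BJK,BMR16,LP}. It requires no information on the sign of the derivative of the period.

\begin{lemma}
\label{lem-count}
If $\mathcal{B}$ is negative definite on $\mathcal{N}$, then there is $\alpha>0$ such that
\begin{equation}
\label{coercive}
\langle\mathcal{L}v,v\rangle\ge\alpha\|v\|^2_{H^1_{\rm per}}\qquad\mbox{whenever}\quad\langle v,1\rangle=\langle v,\phi\rangle=\langle v,\phi'\rangle=0 .
\end{equation}
\end{lemma}

\begin{proof}
The operator and the constraints respect the splitting into even and odd functions. The lowest constrained eigenvalue in each class is attained by a smooth function. By G\aa rding's inequality, it suffices to prove $\langle\mathcal{L}v,v\rangle>0$ for smooth nonzero $v$ that are odd or even and satisfy the constraints.

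Odd functions correspond to the Dirichlet problem on $(0,T/2)$. Since $\phi'$ has no zeros there, it is the ground state, with the simple eigenvalue $0$. This settles the odd case.

Let $v$ be even and put $\zeta:=\phi'v'-\phi''v$. Then $\zeta$ is even, and $\zeta\not\equiv0$ because $v$ is not a multiple of $\phi'$ on $(0,T/2)$. We have $\zeta/(\phi')^2=(v/\phi')'$. For smooth even $Y$, the function $Yv/\phi'$ is odd about $0$ and about $T/2$, so it contributes no constant term at either end. Integration by parts gives
$$
\mathcal{B}(\zeta,Y)=-\int_0^{T/2}\frac{vY'}{\phi'}\,dx .
$$
Taking $Y=\zeta$ and using $\zeta'=-\phi'\mathcal{L}v$, we find $2\mathcal{B}(\zeta,\zeta)=\langle\mathcal{L}v,v\rangle$. For $Y\in\mathcal{N}$, the quotient $Y'/\phi'$ is affine in $\phi$, so the constraints give $\mathcal{B}(\zeta,Y)=0$.

Choose $Y\in\mathcal{N}$ equal to $\zeta$ at $x=0$ and at $x=T/2$. Then
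$$
\mathcal{B}(\zeta,\zeta)=\mathcal{B}(\zeta-Y,\zeta-Y)-\mathcal{B}(Y,Y).
$$
The first term on the right is the convergent integral of a square. Both $\mathcal{B}(\zeta-Y,\zeta-Y)$ and $-\mathcal{B}(Y,Y)$ are therefore nonnegative, and they vanish together only if $\zeta=Y=0$. Hence $\mathcal{B}(\zeta,\zeta)>0$.
\end{proof}

We rescale $\mathcal{B}$ to the interval $0\le s\le1$. Put
$$
\varrho(s):=\frac{R(u_-+\Delta s)}{R(u_+)},\qquad \varepsilon:=\varrho(0),\qquad \varrho(1)=1 .
$$
In the basis $(1-s)^2$, $s^2$, the matrix of $\mathcal{B}$ is
$$
\frac{1}{\Delta^2R(u_+)^{3/2}}\begin{bmatrix}-B_0&B_1\\ B_1&-B_2\end{bmatrix},
$$
where
\begin{align*}
B_0&:=-\fp_0^1s^{-3/2}(1-s)^{5/2}\varrho^{-3/2}\,ds,\\
B_1&:=\int_0^1s^{1/2}(1-s)^{1/2}\varrho^{-3/2}\,ds,\\
B_2&:=-\fp_0^1s^{5/2}(1-s)^{-3/2}\varrho^{-3/2}\,ds .
\end{align*}
We must show that $B_0>0$ and $B_1^2<B_0B_2$.

In case (b) of Theorem \ref{theorem-2}, $R$ is nondecreasing by (\ref{R}), so $\varepsilon\le1$. In case (a) we may also assume $\varepsilon\le1$, because the symmetry $u\mapsto-u$, $f(u)\mapsto-f(-u)$ preserves (a) and exchanges $s$ with $1-s$. The next lemma bounds $\varrho$ from below by means of
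$$
\sigma(s):=\tfrac14(s+s^2+s^3+s^4),\qquad s(1-s)\sigma(s)=\tfrac14(s^2-s^6),
$$
which is the value of $\varrho$ for the solitary wave with $p=5$.

\begin{lemma}
\label{lem-lower}
Assume {\rm (a)} or {\rm (b)} of Theorem \ref{theorem-2}, with $\varepsilon\le1$. Then
\begin{equation}
\label{lower}
\varrho(s)\ge\varepsilon+(1-\varepsilon)\sigma(s),\qquad s\in[0,1].
\end{equation}
\end{lemma}

\begin{proof}
In case (a), $\varrho$ is concave, so $\varrho\ge\varepsilon+(1-\varepsilon)s$. It remains to note that $s\ge\sigma(s)$.

In case (b), consider
$$
D(s):=s(1-s)\bigl[\varrho(s)-\varepsilon-(1-\varepsilon)\sigma(s)\bigr].
$$
Both $D$ and $D'$ vanish at $s=0$ and $s=1$. Since $Q'''=-2f''$, we have
$$
\frac{D'''(s)}{s^3}=30(1-\varepsilon)-\frac{2\Delta}{R(u_+)}\,\frac{f''(u_-+\Delta s)}{s^3},
$$
which is nondecreasing. Thus $D''$ is first nonincreasing and then nondecreasing. So there are $0\le s_1\le s_2\le1$ such that $D$ is convex on $[0,s_1]$ and $[s_2,1]$ and concave on $[s_1,s_2]$. The boundary conditions give $D\ge0$ on the two outer intervals. Concavity then gives $D\ge0$ on the middle one.
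\end{proof}

The lower bound (\ref{lower}) controls all three integrals at once.

\begin{lemma}
\label{lem-det}
If $0<\varepsilon\le1$ and (\ref{lower}) holds, then $B_0>0$, $B_2>0$, and $B_1^2<B_0B_2$.
\end{lemma}

\begin{proof}
We use the comparison rule for finite parts and the values (\ref{values}) from Appendix \ref{app}.

By (\ref{lower}) and the convexity of $t\mapsto t^{-3/2}$, we have $\varrho^{-3/2}\le\varepsilon+(1-\varepsilon)\sigma^{-3/2}$, with equality at $s=1$. The term with $\sigma$ has zero finite part, since
$$
s^{5/2}(1-s)^{-3/2}\sigma^{-3/2}=\frac{8s}{(1-s^4)^{3/2}}=\frac{d}{ds}\,\frac{4s^2}{\sqrt{1-s^4}} .
$$
Therefore
\begin{equation}
\label{B2}
B_2\ge\frac{15\pi}{8}\,\varepsilon .
\end{equation}

Suppose that $\varepsilon\ge1/5$. We use $\varrho\ge\varepsilon$, with equality at $s=0$, to get
$$
B_0\ge\frac{15\pi}{8}\,\varepsilon^{-3/2},\qquad B_1\le\frac{\pi}{8}\,\varepsilon^{-3/2}.
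$$
Together with (\ref{B2}), this gives $B_0B_2/B_1^2\ge225\,\varepsilon^{5/2}>4$.

Suppose now that $\varepsilon\le1/5$, and put $m:=(1-\varepsilon)/4\ge1/5$. We use $\varrho\ge\varepsilon+ms$, again with equality at $s=0$. First,
$$
B_0\ge-\fp_0^\infty s^{-3/2}(\varepsilon+ms)^{-3/2}ds=\frac{4\sqrt m}{\varepsilon^2}.
$$
Second, the inequality of arithmetic and geometric means gives $(\varepsilon+ms)^{3/2}\ge\frac{3\sqrt3}{2}\sqrt\varepsilon\,ms$. Hence
$$
B_1\le\frac{2}{3\sqrt{3\varepsilon}\,m}\int_0^1\sqrt{\frac{1-s}{s}}\,ds=\frac{\pi}{3\sqrt{3\varepsilon}\,m}.
$$
Together with (\ref{B2}), these bounds yield
$$
\frac{B_0B_2}{B_1^2}\ge\frac{405}{2\pi}\,m^{5/2}\ge\frac{405}{2\pi\cdot5^{5/2}}>\frac{64}{56}>1. \qedhere
$$
\end{proof}

The second theorem follows by the standard Lyapunov argument.

\begin{proof}[Proof of Theorem \ref{theorem-2}]
By Lemmas \ref{lem-count}, \ref{lem-lower}, and \ref{lem-det}, the bound (\ref{coercive}) holds. For $K>0$, consider the conserved and translation invariant functional
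$$
S(u):=H(u)+cP(u)+aM(u)+\frac K2\bigl[M(u)-M(\phi)\bigr]^2+\frac K2\bigl[P(u)-P(\phi)\bigr]^2 .
$$
It is smooth near $\phi$ in $H^1_{\rm per}$. By (\ref{ode}), $\phi$ is a critical point, and the second variation there is
$$
\langle\mathcal{L}v,v\rangle+K\langle v,1\rangle^2+K\langle v,\phi\rangle^2 .
$$
Write $v\in\{\phi'\}^\perp$ as the sum of an element of ${\rm span}\{1,\phi\}$ and a function satisfying the constraints in (\ref{coercive}). Young's inequality then shows that the second variation is coercive on $\{\phi'\}^\perp$ if $K$ is large.

Let $d(u)$ denote the $H^1_{\rm per}$ distance from $u$ to the translates of $\phi$. If $d(u)$ is small, the implicit function theorem provides a translate of $u$ of the form $\phi+v$, with $\langle v,\phi'\rangle=0$ and $\|v\|_{H^1_{\rm per}}$ comparable to $d(u)$. Taylor's formula gives
$$
C_1d(u)^2\le S(u)-S(\phi)\le C_2d(u)^2
$$
with $C_1,C_2>0$. Conservation of $S$ and continuity of $t\mapsto d(u(t))$ imply (\ref{orbital}) for small $\delta$.

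Finally, let $f(u)=u^p$ with $1<p\le5$ and $u_->0$. Then $f''>0$, and the logarithmic derivative of $f''(u)/(u-u_-)^3$ is
$$
\frac{p-2}{u}-\frac{3}{u-u_-}<0 .
$$
Thus (b) holds.
\end{proof}

\appendix

\section{Divided differences and finite parts}
\label{app}

We write $G[u_0,\dots,u_j]$ for the divided difference of $G$, with repeated nodes allowed. By the Hermite--Genocchi formula, it equals $1/j!$ times a weighted average of $G^{(j)}$ over the convex hull of the nodes. If $\ell_G$ is the affine function that agrees with $G$ at $u_\pm$, then
\begin{equation}
\label{interp}
G(u)-\ell_G(u)=-(u-u_-)(u_+-u)\,G[u_-,u,u_+].
\end{equation}
The $j$-th derivative of $G[u_-,u,u_+]$ in $u$ is $j!\,G[u_-,u,\dots,u,u_+]$, with $u$ repeated $j+1$ times. Applied to $G=Q$, these facts give (\ref{R}).

The singular integrals in Section \ref{sec-3} are defined as follows. Remove an interval of length $\delta$ at each singular endpoint. The truncated integral has the form $C\delta^{-1}+C_0+o(1)$ in the variable $x$ and $C\delta^{-1/2}+C_0+o(1)$ in the variable $s$. Its finite part is $C_0$. The two variables give the same value: near $x=0$ we have $(1-s)^{-1/2}=C'x^{-1}+\mathcal{O}(x)$, with no constant term, and similarly near $x=T/2$.

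The {\em comparison rule} is the following. If two integrands are ordered and have the same leading singular terms, then their difference is integrable, and their finite parts are ordered in the same way.

One integration by parts gives the two values used in Lemma \ref{lem-det}:
\begin{equation}
\label{values}
\begin{aligned}
\fp_0^1\frac{s^{5/2}\,ds}{(1-s)^{3/2}}&=-5\int_0^1\frac{s^{3/2}\,ds}{(1-s)^{1/2}}=-\frac{15\pi}{8},\\
\fp_0^\infty\frac{ds}{s^{3/2}(\varepsilon+ms)^{3/2}}&=-3m\int_0^\infty\frac{ds}{s^{1/2}(\varepsilon+ms)^{5/2}}=-\frac{4\sqrt m}{\varepsilon^2}.
\end{aligned}
\end{equation}

\end{document}
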